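\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\res}{res}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
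\newcommand{\bK}{\mathbb K}
\newcommand{\sE}{\mathsf E}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\wh}{\widehat}

\title[Spherical objects and Fukaya categories]{Spherical objects in $1$-Calabi--Yau categories and\\ Fukaya categories of framed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Belavin--Drinfeld trichotomy for proper $\mathbb Z$-graded $1$-Calabi--Yau categories generated by a connected finite system of spherical objects. Each spherical object determines a projective curve with a $1$-form without zeros, and is accordingly elliptic, trigonometric or rational. In the elliptic case the category is the derived category of an elliptic curve. In the trigonometric case it is the Fukaya category of a framed surface, which we construct from the category, and the spherical objects are simple closed curves. There is no restriction on the number of generators or on the degrees of the morphisms between them.
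\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. A proper dg category $\CC$ over $k$ is \emph{$1$-Calabi--Yau} if it carries functionals $\Tr:\Hom^1(M,M)\to k$ such that $\Tr(gf)=\Tr(fg)$ and the pairings
\begin{equation}\label{CY}
\Hom^{1-i}(N,M)\ot\Hom^i(M,N)\to k,\qquad g\ot f\mapsto\Tr(gf),
\end{equation}
are perfect. A cyclic $A_\infty$-structure of dimension $1$ provides such functionals, but we only need them on cohomology. An object $X$ is \emph{spherical} if $\Hom^*(X,X)=k\oplus k[-1]$.

We say that spherical objects $X$ and $Y$ \emph{meet} if $\Hom^*(X,Y)\ne0$ and $Y$ is not a shift of $X$. A \emph{spherical system} is a finite collection of at least two spherical objects which is connected under the relation of meeting. A $1$-Calabi--Yau category that is split generated by finitely many spherical objects is an orthogonal sum of categories generated by spherical systems and of copies of the derived category of finite length $k[[x]]$-modules. So only spherical systems need to be understood.

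Examples come from two directions. One is given by simple vector bundles and smooth points on elliptic curves and their degenerations. The other is given by graded simple closed curves on a \emph{framed surface}, by which we mean a compact connected oriented surface with nonempty boundary and a nowhere vanishing vector field. For the Calabi--Yau property in the second case see \cite{BrD}.

Polishchuk \cite{P02} found that triple products in $1$-Calabi--Yau categories solve the associative Yang--Baxter equation. This is a relative of the classical equation, whose nondegenerate solutions Belavin and Drinfeld \cite{BD} divided into elliptic, trigonometric and rational ones. The trigonometric solutions of the associative equation were listed in \cite{P09}, and Lekili and Polishchuk \cite{LP} obtained each of them from two curves on a square-tiled surface. They also showed that a formal solution determines the category generated by a pair $(X,Y)$ with $\Hom^*(X,Y)$ in degree $0$. Such pairs were later described by orders over curves in \cite{P18,P20}. For \emph{abelian} $1$-Calabi--Yau categories, van Roosmalen \cite{vR} showed that only $k[[x]]$ and elliptic curves occur.

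These results leave open whether surfaces are only a source of examples or are forced on us by \eqref{CY}. Once there are more objects, or morphisms in several degrees, triple products no longer suffice: on a surface, polygons with any number of sides can contribute. The purpose of this paper is to show that surfaces are forced, except in one degenerate case. We begin by attaching a curve to a spherical object.

\medskip\noindent
{\bf Theorem A}. {\it Let $X$ and $Y$ be spherical objects which meet in a $1$-Calabi--Yau category $\CC$, and let $W$ be the graded endomorphism algebra of $Y$ in the quotient $\CC/\lan X\ran$. Then $W$ is finite over its center, which is a finitely generated domain of dimension one. The corresponding smooth projective curve $C_X$ does not depend on $Y$. The trace determines a rational $1$-form $\omega$ on $C_X$, and $\omega$ has no zeros.}

\medskip
There are three possibilities for $(C_X,\omega)$. We call $X$
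\begin{itemize}
\item \emph{elliptic} if $C_X$ has genus one and $\omega$ is regular;
\item \emph{trigonometric} if $C_X=\mathbb P^1$ and $\omega=c\,dz/z$ with $c\in k^*$;
\item \emph{rational} if $C_X=\mathbb P^1$ and $\omega=dx$.
\end{itemize}
They correspond to the smooth, the nodal and the cuspidal cubic.

For a framed surface $\Sigma$, let $\FF(\Sigma)$ be its compact Fukaya category, in the combinatorial model recalled in Sec.~\ref{model}. Let $\FF^\circ(\Sigma)$ be the orthogonal complement of the graded curves parallel to the boundary. Such curves exist only at boundary components of winding number zero. Our main result is the following.

\medskip\noindent
{\bf Theorem B}. {\it Let $\CC$ be a $1$-Calabi--Yau category split generated by a spherical system.

\noindent (i) If $\CC$ contains an elliptic object $X$, then $\CC\simeq D^b(C_X)$.

\noindent (ii) If $\CC$ contains a trigonometric object, then $\CC\simeq\FF^\circ(\Sigma)$ for some framed surface $\Sigma$.}

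\medskip
These are equivalences of dg categories. Thus a condition on a single object implies that all the higher products among all the generators are those of curves on a surface. Together with the classification of objects in \cite{HKK}, this characterizes configurations of simple closed curves algebraically.

\medskip\noindent
{\bf Theorem C}. {\it Let $\CC$ be split generated by a spherical system $X_1,\dots,X_N$. Then all spherical objects of $\CC$ have the same type. This type is trigonometric if and only if the full subcategory on $X_1,\dots,X_N$ is quasi-equivalent to one formed by graded simple closed curves with rank one local systems on a framed surface.}

\medskip
We do not classify the rational categories. They include the perfect complexes on the cuspidal cubic and all formal spherical systems (Remark~\ref{rational}). Nor do we treat $\mathbb Z/2$-graded categories, which would be needed for closed surfaces of higher genus. Results such as \cite{AS,Op}, which identify spherical objects with curves, start from a given surface. Here the surface has to be produced.

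The proof of Theorem B has three steps. First, every spherical system can be replaced by just two objects $X,Y$, at the price of allowing arbitrary degrees in $\Hom^*(X,Y)$. Second, $W$ is a Lagrangian subalgebra of a graded matrix algebra over $k((x))$. In the trigonometric case this forces its completion at the poles of $\omega$ to be Morita equivalent to the gentle algebra of a ribbon graph. The edges of this graph will be the arcs into which $X$ cuts $Y$. Third, whenever the completion is not formal, its first nontrivial higher product allows us to delete an edge. We end with a formal algebra, from which the surface is read off.

Several ingredients have antecedents. When $\Hom^*(X,Y)$ lies in one degree, the algebra $W$ and its finiteness over the center are due to Polishchuk \cite{P18}, who built on \cite{vR}. Isotropic subalgebras at the node appear in \cite{P20}. Passing from a Lagrangian subalgebra to a curve is the method of \cite{BG,Ab} for the classical equation. The link between nodal orders and gentle algebras is from \cite{BDr}. The relation between Hochschild classes of gentle algebras and faces, which we reprove in the form we need, is known from \cite{BK,CSSS,BSW}. Deleting a side of a polygon is a move from \cite{HKK}, and the description of an annulus by a weighted projective line is from \cite{STZ,PS}.

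Section~\ref{sec1} contains the reduction to two generators and the proof of Theorem A. In Section~\ref{sec2} we describe a category with a trigonometric object by a finite combinatorial datum. In Section~\ref{sec3} we turn this datum into a surface and prove Theorems B and C.

\medskip\noindent
{\it Conventions}. Categories are $\mathbb Z$-graded dg categories, pretriangulated and split closed unless given by a list of objects. Proper means that each total space $\Hom^*(M,N)=H^*\hom(M,N)$ is finite dimensional. Functors and fibre products are meant in the homotopical sense. We write $\lan\dots\ran$ for the split generated subcategory and $\cA/\cS$ for the split closure of the dg quotient \cite{Dr}. Modules are right modules unless they are the spaces on which a matrix algebra acts.

\section{The curve of a spherical object}\label{sec1}

\subsection{Gluing and completion}

\begin{lem}\label{glue}
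Let $F:\cA\to\cA'$ be a functor and $\cS\subset\cA$ a thick subcategory. Assume that $F$ is a quasi-isomorphism on $\hom(T,M)$ and on $\hom(M,T)$ for all $T\in\cS$, $M\in\cA$, and identify $\cS$ with its image. Then
\[\cA\simeq \cA/\cS\times_{\cA'/\cS}\cA'.\]
\end{lem}

\begin{proof}
The fibre of $\hom_\cA(M,N)\to\hom_{\cA/\cS}(M,N)$ is
\begin{equation}\label{fibre}
\hom(-,N)\ot^L_\cS\hom(M,-)
\end{equation}
by \cite{Dr}. It is unchanged by $F$, so the functor from $\cA$ to the fibre product is fully faithful.

Its image is thick. To show that it contains an object $(M_1,M_2,\psi)$, we may therefore add to this object its shift by one. Then $M_1$ is a cone of a morphism in the Verdier quotient, so it comes from some $M\in\cA$. The isomorphism $\psi$ is given by morphisms $FM\to M'\leftarrow M_2$ with cones in $\cS$. They lift to morphisms in the fibre product with cones of the form $(0,T)$, and these come from $\cS$.
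\end{proof}

For the completion of a smooth curve or orbifold curve at finitely many points, this is the usual formal gluing of perfect complexes.

\begin{lem}\label{morita}
Let $R$ be a Dedekind domain or a finite product of fields, and let $\UU$ be a faithful finitely generated graded projective $R$-module.

\noindent (i) If $B$ is a dg algebra with $H^*B=\End_R(\UU)$, there is an equivalence $\Perf(B)\simeq\Perf(R)$ which sends $B$ to $\UU$ and induces the given identification.

\noindent (ii) Let $R\to R'$ be a homomorphism of commutative $k$-algebras. A functor $\Perf(R)\to\Perf(R')$ which sends $\UU$ to $\UU\ot R'$ and induces the natural map on graded endomorphisms is the extension of scalars.
\end{lem}

\begin{proof}
The module $R$ is a summand of a finite sum of shifts of $\UU$, and conversely. The corresponding summand of a sum of shifts of $B$ generates $\Perf(B)$. Its endomorphism algebra has cohomology $R$ in degree zero, so it is quasi-isomorphic to $R$. This gives (i). In (ii), the same idempotent shows that the bimodule defining the functor has cohomology $R'$, in degree zero, with the standard actions.
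\end{proof}

\begin{lem}\label{complete}
Let $B$ be a dg algebra, $W=H^*B$, and $f\in W^0$ a central non-zero-divisor. Put $B/f=\Cone(f:B\to B)$ and $\cS=\lan B/f\ran$.

\noindent (i) The graded endomorphism algebra of $B$ in $\Perf(B)/\cS$ is $W[f^{-1}]$.

\noindent (ii) There are a dg algebra $\wh B$ and a functor $\Perf(B)\to\Perf(\wh B)$, $B\mapsto\wh B$, which induces the degreewise completion $W\to\wh W=\varprojlim W/f^mW$ and satisfies the assumption of Lemma~\ref{glue} for $\cS$.
\end{lem}

\begin{proof}
Let $LB$ be the homotopy colimit of $B\xrightarrow{f}B\xrightarrow{f}\cdots$. It has cohomology $W[f^{-1}]$, so it is right orthogonal to $B/f$. The fibre $\Gamma B$ of $B\to LB$ lies in the localizing subcategory generated by $B/f$. So $\Gamma B\to B\to LB$ is the localization triangle, and (i) follows.

The cohomology of $\Gamma B[1]$ is $I=W[f^{-1}]/W$, which has projective dimension at most one. Hence $\Ext^1_W(I,I)$ is a quotient of $\Ext^1_W(I,W[f^{-1}])=0$. It follows that $\Hom^*(\Gamma B,\Gamma B)=\End_W(I)=\wh W$. Take $\wh B=\hom(\Gamma B,\Gamma B)$ and the functor $\Gamma$.

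For $T\in\cS$ we have $\hom(T,LB)=0$. We also have $\hom(LB,T)=0$, since $f$ acts nilpotently on $H^*T$. These two vanishings give the assumption of Lemma~\ref{glue}.
\end{proof}

\subsection{Stalks at a spherical object}

From now on $\CC$ is $1$-Calabi--Yau. Put $\OO=k[[x]]$ and $\KK=k((x))$. Let $\TT=\lan k\ran\subset\Perf(\OO)$ be the category of torsion complexes.

Let $X\in\CC$ be spherical. A minimal strictly unital $A_\infty$-structure on $k\oplus k[-1]$ has no higher products, for degree reasons. So we can fix an identification $\lan X\ran=\TT$ under which $X=k$.

\begin{lem}\label{stalk}
There is a functor $\CC\to\Perf(\OO)$, $M\mapsto\wh M$, which extends the inclusion of $\TT$ and satisfies the assumption of Lemma~\ref{glue} for $\TT$.
\end{lem}

\begin{proof}
The derived category of dg modules over $\TT$ is equivalent to the category of derived complete complexes of $\OO$-modules \cite{DG}. So there is a complete complex $\wh M$, functorial in $M$, with $\hom_\CC(T,M)=\hom_\OO(T,\wh M)$ for $T\in\TT$. It is perfect because $\Hom^*(k,\wh M)$ is finite dimensional. Clearly $\wh T=T$.

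If $g\in\Hom^i(M,T)$ is nonzero, then by \eqref{CY} some composition $gf\in\Hom^1(T,T)$ is nonzero. Hence $\Hom^i(M,T)\to\Hom^i(\wh M,T)$ is injective. By \eqref{CY} and local duality, both spaces have the dimension of $\Hom^{1-i}(T,M)$.
\end{proof}

We call $\wh M$ the \emph{stalk} of $M$ at $X$. Lemma~\ref{glue} gives
\begin{equation}\label{square}
\CC\simeq\CC/\lan X\ran\times_{\Perf(\KK)}\Perf(\OO),
\end{equation}
and hence long exact sequences
\begin{multline}\label{MV}
\cdots\to\Hom^i_\CC(M,N)\to\Hom^i_{\CC/\lan X\ran}(M,N)\oplus\Hom^i_\OO(\wh M,\wh N)\\
\to\Hom^i_\OO(\wh M,\wh N)\ot\KK\xrightarrow{\ \delta\ }\Hom^{i+1}_\CC(M,N)\to\cdots
\end{multline}

\begin{lem}\label{split}
If the cohomology of $\wh M$ has nonzero torsion, then $X\in\lan M\ran$. If $Y$ is spherical and meets $X$, then $\wh Y\simeq V\ot\OO$ for a nonzero graded vector space $V$.
\end{lem}

\begin{proof}
A perfect complex over $\OO$ is a sum of shifts of $\OO$ and of modules $\OO/x^m$. The inclusion and the projection of a torsion summand $T$ of $\wh M$ lift to $\CC$ by Lemma~\ref{stalk}. So $T$ is a summand of $M$. Any nonzero $T$ split generates $\TT$, which proves the first claim.

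Since $Y$ is indecomposable, torsion in $\wh Y$ would put $Y$ in $\TT$. But the only spherical objects of $\TT$ are the shifts of $X$. Finally, $V\neq0$ because $\Hom^*(X,Y)\ne0$.
\end{proof}

\subsection{Reduction to two generators}

\begin{prop}\label{two}
Assume that $\CC$ is split generated by a spherical system, and let $X\in\CC$ be any spherical object. Then $\CC=\lan X,Y\ran$ for some spherical $Y$ which meets $X$.
\end{prop}

\begin{proof}
For a spherical $Z$, the twist $T_ZM=\Cone(\hom(Z,M)\ot Z\to M)$ is an autoequivalence \cite{ST}. The map $M\to T_Z^mM$ is invertible in $\CC/\lan Z\ran$. If the stalk $\wh M$ at $Z$ is free, this map induces the inclusion $\wh M\subset x^{-m}\wh M$.

We claim that if $X$ and $Y$ both meet $Z$, then for large $m$
\begin{equation}\label{three}
\Hom^*(X,T_Z^mY)\ne0\quad\text{and}\quad\lan X,T_Z^mY\ran=\lan X,Y,Z\ran.
\end{equation}
Take stalks at $Z$. As $\CC$ is proper, \eqref{MV} shows that some homogeneous morphism from $X$ to $Y$ in $\CC/\lan Z\ran$ has a nonzero image $w:\wh X\ot\KK\to\wh Y\ot\KK$. For large $m$ we have $w(\wh X)\subset x^{1-m}\wh Y$. By \eqref{MV} there is a morphism from $X$ to a shift of $T_Z^mY$ whose stalk is $w:\wh X\to x^{-m}\wh Y$. This map of free modules is nonzero and divisible by $x$, so its cokernel has torsion. By Lemma~\ref{split}, $Z\in\lan X,T_Z^mY\ran$. This proves \eqref{three}.

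Now $X$ is not orthogonal to all the generators. So it meets one of them, or it is a shift of one of them and meets a neighbour of that one. Hence there is some $Y$ meeting $X$.

Suppose $\lan X,Y\ran\ne\CC$. By connectedness, some generator $Z\notin\lan X,Y\ran$ meets $X$ or $Y$. If it meets only $Y$, replace it by $T_YZ$. This object still meets $Y$, and
\[\Hom^*(X,T_YZ)\simeq\Hom^*(Y,Z)\ot\Hom^*(X,Y)[1]\ne0.\]
If it meets only $X$, replace it by $T_XZ$. The subcategory $\lan X,Y,Z\ran$ is unchanged, and now $Z$ meets both objects.

Replace $Y$ by the object $T_Z^mY$ of \eqref{three}. It is not a shift of $X$, because $Z\notin\lan X\ran$, so it meets $X$. The new subcategory $\lan X,Y\ran$ contains more of the generators than the old one, and we finish by induction.
\end{proof}

\subsection{A Lagrangian subalgebra}

Let $Y$ meet $X$, and write $\wh Y=V\ot\OO$ for its stalk at $X$. Put
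\[B=\hom_{\CC/\lan X\ran}(Y,Y),\qquad W=H^*B,\qquad\fM=\End(V)\ot\KK,\qquad\fM_+=\End(V)\ot\OO.\]
We write $\str$ for the supertrace, which vanishes in nonzero degrees.

\begin{lem}\label{residue}
There is a generator $\omega$ of $\OO\,dx$, depending only on the restriction of $\Tr$ to $\lan X\ran$, such that $\Tr\delta(a)=\res(\str(a)\,\omega)$ for all $a\in\fM^0$.
\end{lem}

\begin{proof}
For $P\in\Perf(\OO)$ put $\Gamma P=P\ot(\KK/\OO)[-1]$. The usual trace of perfect complexes gives a map $\tr:\Hom^1(P,\Gamma P)\to\KK/\OO$. It satisfies $\tr(gf)=\tr(fg)$ for morphisms $f:P\to T$ and $g:T\to P$ of total degree $1$, where $T\in\TT$.

For $T_m=\OO/x^m$, the map $\tr$ identifies $\Ext^1(T_m,T_m)$ with $x^{-m}\OO/\OO$. So on this space $\Tr=\lambda_m\circ\tr$ for a functional $\lambda_m$. Let $i:T_m\to T_{m+1}$ be the inclusion. Every class in $\Ext^1(T_m,T_m)$ has the form $ui$ with $u\in\Ext^1(T_{m+1},T_m)$. Comparing $ui$ with $iu$ shows that $\lambda_{m+1}$ extends $\lambda_m$.

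We obtain a functional $\lambda$ on $\KK/\OO$. It equals $\res(\,\cdot\,\omega)$ for a unique $\omega\in\OO\,dx$, and $\omega$ is a generator because $\lambda_1\ne0$. Every object of $\TT$ is a sum of shifts of the $T_m$. So cyclicity gives $\Tr=\lambda\circ\tr$ on all of $\TT$.

For $M=N=Y$ the complex \eqref{fibre} is $\hom(\wh Y,\Gamma\wh Y)$, and $\delta(a)$ is the image of the boundary class $\partial a\in\Hom^1(\wh Y,\Gamma\wh Y)$. As $\wh Y$ is compact, $\partial a=gf$ factors through some $T\in\TT$. Lift $f$ and $g$ to $\CC$. Then
\[\Tr\delta(a)=\Tr(gf)=\Tr(fg)=\lambda\tr(fg)=\lambda\tr(\partial a)=\pm\lambda(\str a).\]
The sign is universal, and we absorb it into $\omega$.
\end{proof}

Choose the coordinate $x$ so that $\omega=dx$. Equip $\fM$ with the nondegenerate supersymmetric form $(a,b)=\res(\str(ab)\,\omega)$. Note that $\fM_+^\perp=\fM_+$.

\begin{prop}\label{lagr}
The map $W\to\fM$ is injective, and
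\[W\cap\fM_+=k,\qquad W+\fM_+=1^\perp,\qquad W^\perp=W.\]
\end{prop}

\begin{proof}
The identity of $Y$ has nonzero stalk, and $\delta$ maps onto $\Hom^1(Y,Y)=k$ by Lemma~\ref{residue}. So \eqref{MV} becomes
\[0\to k\to W\oplus\fM_+\to\fM\xrightarrow{(\,\cdot\,,1)}k\to0.\]
This proves everything except the last equality. The subalgebra $W$ lies in $1^\perp$, so it is isotropic. Conversely, an element of $W^\perp$ lies in $1^\perp$, so it is $w+m$ with $w\in W$ and $m\in\fM_+$. Then $m$ is orthogonal to $W+\fM_+=1^\perp$. Hence $m\in k$.
\end{proof}

\subsection{Proof of Theorem A}

Let $n=\dim V$. For $u\in\End(V)$ and $m\ge2$, the algebra $W$ contains an element of $x^{-m}u+\fM_+$. In particular $W$ spans $\fM$ over $\KK$, so its center is $\ZZ=W\cap\KK$.

There is a multilinear noncommutative polynomial whose values on $n\times n$ matrices are scalar and not all zero (linearize the polynomial of \cite{Fo}). Evaluating it on the above elements, we see that $\ZZ$ contains elements with poles of every large order.

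Take $g\in\ZZ$ with a pole of order $m>0$. Filtering by the order of the pole, and using $W\cap\fM_+=k$, we find that $\ZZ$ and $W$ are free $k[g]$-modules of ranks $m$ and $n^2m$. So the fraction field $K\subset\KK$ of $\ZZ$ is the function field of a smooth projective curve $C_X$. It contains an element of valuation one, so $\KK$ is its completion at a point $p$. Since $g$ has degree $m$, its only pole is $p$. Hence the normalization of $\ZZ$ is $R_X=\OO(C_X\setminus p)$.

The algebra $KW$ has dimension $n^2$ over $K$, so $KW\ot_K\KK=\fM$. By Tsen's theorem $KW=\End_K(U)$ for some vector space $U$. Let $\theta\in\End(V)$ be the degree operator. The derivation $[\theta,\cdot\,]$ preserves $KW$ and is inner there. So $\theta$ differs from an element of $KW$ by a scalar in $\KK$. Taking ordinary traces shows that this scalar lies in $K$. Thus $\theta\in KW$, and it defines a grading on $U$ with $U\ot_K\KK\simeq V\ot\KK$.

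Since $W$ is finite over $\ZZ$, it preserves some graded $R_X$-lattice $\UU\subset U$. Put $A=\End_{R_X}(\UU)\supset W$. By Serre duality, the annihilator of the sections of a vector bundle over $C_X\setminus p$, under the residue at $p$, is the space of $1$-forms with values in the dual bundle. Writing $\Omega$ for the regular $1$-forms on $C_X\setminus p$, we get
\begin{equation}\label{sandwich}
\omega^{-1}\Omega\cdot A=A^\perp\subset W^\perp=W\subset A.
\end{equation}
Hence $\omega^{-1}\Omega\subset R_X$. So $\omega$ is a rational form on $C_X$ without zeros away from $p$. At $p$ it is a generator.

Finally, let $Y'$ be another spherical object meeting $X$, with center $\ZZ'\subset\KK$. By \eqref{MV}, the image of $\Hom^*_{\CC/\lan X\ran}(Y,Y')$ in $\Hom^*_\OO(\wh Y,\wh Y')\ot\KK$ is nonzero, and it has finite dimensional intersection with $\Hom^*_\OO(\wh Y,\wh Y')$. This image is a module over $\ZZ\ZZ'$. So $\ZZ\ZZ'\cap\OO$ is finite dimensional. Then $\ZZ$ and $\ZZ'$ both have finite codimension in $\ZZ\ZZ'$, and they have the same fraction field. \qed

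\begin{rem}\label{rational}
The type of $X$ does not depend on the trace. Indeed, another trace gives a form $g\omega$ with $g\in W^\perp\cap\fM_+=k$. Also, by \eqref{sandwich}, $X$ is rational if and only if $x^{-2}\in W$.

Suppose that the endomorphism algebra of a spherical system is formal. Its grading gives autoequivalences which fix $X$ and $Y$ and rescale $\omega$ by arbitrary constants. This is possible only in the rational case.
\end{rem}

\section{Trigonometric objects and gentle algebras}\label{sec2}

\subsection{Ribbon data}

\begin{defi}
A \emph{ribbon datum} $\Delta$ consists of two nonempty finite ordered sets $S_0$ and $S_\infty$, a fixed point free involution $h\mapsto\bar h$ of $S=S_0\sqcup S_\infty$, and integers $d_h$ for $h\in S$. We put $s_h=(-1)^{d_h}$ on $S_0$ and $s_h=-(-1)^{d_h}$ on $S_\infty$, and we require
\begin{equation}\label{parity}
s_{\bar h}=-s_h.
\end{equation}
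\end{defi}

Let $h^+$ be the cyclic successor of $h$ in $S_0$ or $S_\infty$. We have a ribbon graph with vertices $0,\infty$ and half-edges $S$. Its set of edges $\sE$ consists of the pairs $e(h)=\{h,\bar h\}$. Its \emph{faces} are the orbits of $\phi(h)=\overline{h^+}$.

Put $t_0=z$, $t_\infty=z^{-1}$ and $\bK=k((t_0))\times k((t_\infty))$. Let $V_\Delta$ be the graded $\bK$-module whose $q$-component has a basis $v_h$, $h\in S_q$, with $\deg v_h=d_h$. Let $1_h$ be the projector onto $v_h$. The \emph{arrow} $a_h$ is the operator which sends $v_h$ to $v_{h^+}$, or to $t_qv_{h^+}$ if $h$ is last in $S_q$, and kills the other basis vectors. Its degree is $|a_h|=d_{h^+}-d_h$.

The operators $1_h$ and $a_h$ topologically generate a hereditary order $H$, which consists of the matrices over $k[[t_q]]$ that are triangular modulo $t_q$. Its radical $J$ is generated by the arrows, and $H/J=k^S$. Define
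\[G=G(\Delta)=H\times_{k^S}k^{\sE},\qquad 1_e=1_h+1_{\bar h}\ \text{ for }e=e(h).\]
This is a completed gentle algebra. It has vertices $\sE$, arrows $a_h:e(h)\to e(h^+)$ and relations $a_{\phi(h)}a_h=0$. Its \emph{paths} are the $1_e$ and the products $\cdots a_{h^{++}}a_{h^+}a_h$. They form a topological basis.

For a face $P$ put
\[w(P)=\sum_{h\in P}(1-|a_h|).\]
By \eqref{parity} we have $s_{\phi(h)}=(-1)^{1-|a_h|}s_h$. Therefore \emph{$w(P)$ is even}.

Using the functor $-\ot_GV_\Delta$ and extension of scalars, we define
\[\PP(\Delta)=\Perf(G)\times_{\Perf(\bK)}\Perf(k[z^{\pm1}]).\]

\begin{ex}
If there is one edge and $d_h=0$, then $G=k[[t_0,t_\infty]]/(t_0t_\infty)$. In this case $\PP(\Delta)$ is the category of perfect complexes on the nodal cubic.
\end{ex}

\subsection{The algebra $W$ near the poles}

Let $X$ be trigonometric. Choose the coordinate $z$ on $C_X$ with $\omega=c\,dz/z$ and $z(p)=1$. Put $f=z/(z-1)^2$. Then \eqref{sandwich} reads $fA\subset W\subset A$. Let $\wh W\subset\End_\bK(\UU\ot\bK)$ be the $f$-adic completion of $W$.

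\begin{prop}\label{nodal}
There are a ribbon datum $\Delta$ and an idempotent $\epsilon\in\wh W^0$ with $\wh W\epsilon\wh W=\wh W$, together with an isomorphism $\epsilon(\UU\ot\bK)\simeq V_\Delta$ which identifies $\epsilon\wh W\epsilon$ with $G(\Delta)$.
\end{prop}

\begin{proof}
By the residue theorem, $\mathfrak l=W/fA$ is a Lagrangian subalgebra of $\End(\UU|_0)\times\End(\UU|_\infty)$ for the form $\str_0-\str_\infty$. The algebra $\wh W$ is the preimage of $\mathfrak l$ in the completion of $A$.

Choose graded composition series of the $\mathfrak l$-modules $\UU|_0$ and $\UU|_\infty$. Denote their factors by $U_h$, for $h\in S_0$ and $h\in S_\infty$ respectively. Let $\mathfrak p\supset\mathfrak l$ be the stabilizer of the two flags and $\mathfrak n$ its radical. Then $\mathfrak n=\mathfrak p^\perp\subset\mathfrak l$, and $L=\mathfrak l/\mathfrak n$ is Lagrangian in $\prod_h\End(U_h)$.

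By the graded form of Burnside's theorem, $L$ maps onto each factor. Hence $L=\prod_{e}\End(U_e)$, and for each $h$ we have $U_h\simeq U_{e(h)}[-d_h]$ as an $L$-module. We normalize the gradings so that $U_e^0\ne0$.

Isotropy of the factor $\End(U_e)$ says that $\sum_{e(h)=e}s_h=0$. So each $e$ occurs for at least two indices $h$. On the other hand, $\sum_h\dim\End(U_h)=2\dim L$. So each $e$ occurs exactly twice. This defines the involution and proves \eqref{parity}.

In each $\End(U_e)$ choose a degree zero projector onto a vector of degree zero. Lift these to orthogonal idempotents $1_e\in\wh W^0$, and put $\epsilon=\sum 1_e$. The kernel of $\wh W\to L$ is topologically nilpotent, so $\epsilon$ generates the unit ideal.

On $\epsilon\,\UU|_q$ we get a complete flag with quotients of degrees $d_h$. The algebra $\epsilon\wh W\epsilon$ consists of the integral matrices which preserve these flags modulo $t_q$ and act by equal scalars on the quotients $h$ and $\bar h$. In an adapted homogeneous basis this is $G(\Delta)$.
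\end{proof}

\subsection{$A_\infty$-structures on $G$}

Hochschild cochains will be normalized and taken over $k^\sE$. For $h\in S$ write $h_i=\phi^i(h)$, and consider the words
\[u_n(h)=(a_{h_{n-1}},\dots,a_{h_1},a_{h_0}).\]
Consecutive letters of such a word have product zero.

\begin{lem}\label{HH}
Let $n\ge3$, and let $c$ be a Hochschild $n$-cocycle of $G$ with values in $G$, of internal degree $2-n$. If $c$ is not a coboundary, then there is a face $P$ with $|P|=n$ and $w(P)=2$ such that $c(u_n(h))\notin J$ for all $h\in P$.
\end{lem}

\begin{proof}
Let $G_0\subset G$ be the span of the paths. It is a quadratic monomial algebra, hence Koszul. The minimal resolutions of its vertex modules $k_e$ have differentials given by arrows, and they remain exact after completion. So $\Ext^*_G(k_e,k_{e'})=\Ext^*_{G_0}(k_e,k_{e'})$.

This says that restriction of cochains from $G$ to $G_0$ is a quasi-isomorphism for the coefficients $\Hom_k(k_e,k_{e'})$. The same follows for the coefficients $G/J^m$ by induction. It follows for $G$ by passing to the limit, as the transition maps are surjective. By the Koszul resolution, we may further restrict cochains to the words $u_m(h)$.

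The resulting complex has a topological basis of pairs $(u,\gamma)$, where $u=u_m(h)$ and $\gamma$ is a path with the same endpoints as $u$. Let $a$ and $a'$ be the arrows which prolong $u$ along its face on the left and on the right. The differential is
\[(u,\gamma)\mapsto\pm(au,a\gamma)\pm(ua',\gamma a'),\]
where pairs with zero second entry are omitted. We call the two terms the left and the right \emph{extension}.

Two arrows enter and two arrows leave each vertex of the quiver. So if $\gamma$ has positive length, then $a\gamma\neq0$ exactly when $u$ and $\gamma$ have different leftmost letters, and similarly on the right. Moreover, $u$ and $\gamma$ cannot share two consecutive letters. Call a pair \emph{reduced} if $\gamma$ has length zero, or if it shares neither its leftmost nor its rightmost letter with $u$. Then every pair whose word has length at least $3$ comes from a reduced pair, with a nonempty word, by at most one extension on each side.

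Consider a reduced pair $(u_m(h),\gamma)$. If $\gamma$ has positive length, or if it has length zero and $h_m=\bar h_0$, then $a\gamma a'\ne0$. In this case the pair and its three extensions span an acyclic direct summand of the complex. In the remaining case $\gamma$ has length zero and $h_m=h_0$. It contributes the pairs
\[(u_m(h),1_{e(h)})\quad\text{and}\quad(u_{m+1}(h),a_h),\qquad h\in P,\quad m=j|P|,\]
for faces $P$ and integers $j\ge1$. Their total degrees, that is, word length plus internal degree, are $jw(P)$ and $jw(P)+1$.

The cocycle $c$ has total degree $2$, and $w(P)$ is even. So, up to a coboundary, $c$ is a sum $\sum c_h\,(u_n(h),1_{e(h)})$ over the faces with $|P|=n$ and $w(P)=2$. Here $c_h$ is the constant term of $c(u_n(h))$. The cocycle condition gives $c_{\phi(h)}=\pm c_h$, which proves the lemma.
\end{proof}

\begin{prop}\label{formal}
Let $D$ be a dg category with objects $Y_e$, $e\in\sE$, and cohomology $G(\Delta)$. There is a ribbon datum $\Delta'$, obtained from $\Delta$ by deleting edges, such that the objects $Y_e$, $e\in\sE'$, split generate $\Perf(D)$ and span a formal subcategory with cohomology $G(\Delta')$.
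\end{prop}

\begin{proof}
We use induction on $|\sE|$. Pass to a strictly unital minimal model. If $m_3,\dots,m_{n-1}$ vanish, then $m_n$ is a cocycle. If it is a coboundary, a gauge transformation of order $n-1$ removes it. These transformations converge, so $D$ is formal unless the process stops.

Suppose it stops at some $n\ge3$, and let $P$ be the face which Lemma~\ref{HH} gives for $m_n$. If $P$ were stable under $h\mapsto\bar h$, it would also be stable under $h\mapsto h^+$. Then $\sum_{h\in P}|a_h|=0$, and $w(P)=n\ne2$. Hence there is $h\in P$ with $\bar h\notin P$. Put $e=e(h)$. Then $e(h_i)\neq e$ for $0<i<n$.

We claim that the objects other than $Y_e$ split generate. By \cite{Ne}, it suffices to show that a module $N$ whose cohomology vanishes on all of them is zero. Take a minimal model of $N$ and an element $v\in N(e)$. Consider the $A_\infty$-relation for the inputs $v,a_{h_{n-1}},\dots,a_{h_0}$. Terms in which a proper subword acts on $v$ vanish, since they pass through some $N(e(h_i))=0$. Terms in which a proper subword is multiplied out vanish too, since $m_2$ is zero on consecutive letters and $m_3=\dots=m_{n-1}=0$. What remains is
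\[v\cdot m_n(u_n(h))=0.\]
The element $m_n(u_n(h))$ is invertible in $1_eG1_e$. So $v=0$, which proves the claim.

Neither $S_0$ nor $S_\infty$ is contained in $e$. Indeed, if $S_q$ were $\{h\}$ or $\{\bar h\}$, then $h$ and $\bar h$ would lie in the same face. If it were $\{h,\bar h\}$, then $|P|=1$. So deleting $e$ gives a ribbon datum. Its algebra is $(1-1_e)G(1-1_e)$, acting on $(1-1_e)V_\Delta$, and the induction applies.
\end{proof}

\subsection{Reconstruction of the category}

\begin{prop}\label{recon}
Let $\CC=\lan X,Y\ran$, where $X$ is trigonometric and $Y$ meets $X$. Then $\CC\simeq\PP(\Delta')$ for some ribbon datum $\Delta'$.
\end{prop}

\begin{proof}
We have $\CC/\lan X\ran=\Perf(B)$. Put $\cS=\lan B/f\ran$. By Lemmas~\ref{glue} and~\ref{complete},
\[\Perf(B)\simeq\Perf(\wh B)\times_{\Perf(\wh B)/\cS}\Perf(B)/\cS.\]
The functor from $\Perf(B)$ to $\Perf(\KK)$ factors through $\Perf(B)/\cS$, since $f$ is invertible in $\KK$.

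Put $R=R_X[f^{-1}]=k[z^{\pm1},(z-1)^{-1}]$. We have
\[W[f^{-1}]=\End_R(\UU\ot R),\qquad\wh W[f^{-1}]=\End_\bK(\UU\ot\bK).\]
By Lemma~\ref{morita}, the two quotient categories are $\Perf(R)$ and $\Perf(\bK)$, and the functors from $\Perf(R)$ to $\Perf(\bK)$ and to $\Perf(\KK)$ are extensions of scalars. Also
\[\Perf(R)\times_{\Perf(\KK)}\Perf(\OO)\simeq\Perf(k[z^{\pm1}])\]
by Lemma~\ref{glue}. So \eqref{square} becomes
\[\CC\simeq\Perf(\wh B)\times_{\Perf(\bK)}\Perf(k[z^{\pm1}]).\]

By Proposition~\ref{nodal}, the summands $Y_e$ of $\wh B$ cut out by the idempotents $1_e$ split generate $\Perf(\wh B)$ and have cohomology category $G(\Delta)$. Proposition~\ref{formal} gives $\Perf(\wh B)\simeq\Perf(G')$, where $G'=G(\Delta')$.

The resulting functor $\Perf(G')\to\Perf(\bK)$ sends $G'$ to $V_{\Delta'}$, with the standard action on cohomology. Hence it factors through $\Perf(G')/\lan G'/f\ran$. The functor $-\ot_{G'}V_{\Delta'}$ identifies this quotient with $\Perf(\bK)$, because $G'[f^{-1}]=\End_\bK(V_{\Delta'})$. By Lemma~\ref{morita}(ii) the two functors are isomorphic.
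\end{proof}

\section{Fukaya categories from ribbon data}\label{sec3}

\subsection{The compact Fukaya category}\label{model}

We use the combinatorial model of \cite[Sec.~3]{HKK}; see also \cite{STZ}. Let $\Sigma$ be a compact oriented surface with a line field, which retracts onto a trivalent graph. The arcs dual to the edges cut $\Sigma$ into triangles. Grading the arcs assigns a degree to every corner, and the three degrees in a triangle add up to $1$. Every assignment with this property comes from a line field.

The line field is orientable, that is, it comes from a framing, exactly when the arcs can be oriented according to the following \emph{parity rule}: a corner has odd degree if and only if one of its arcs points towards it and the other points away.

The wrapped Fukaya category is the homotopy colimit of the categories of the triangles, and it does not depend on the graph. We let $\FF(\Sigma)$ be the category of its modules with finite dimensional cohomology. Thus $\FF(\Sigma)$ is a homotopy limit. An object consists of a complex $M_\varepsilon\in\Perf(k)$ for each edge $\varepsilon$ and, for each vertex, an exact triangle on the three adjacent complexes with maps of the prescribed degrees.

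A graded closed curve with a local system defines an object. One pulls the curve tight to a reduced path in the graph, and takes for $M_\varepsilon$ the sum of the shifted fibres over the passages through $\varepsilon$.

\subsection{The surface of a ribbon datum}

Given $\Delta$, take a circle and mark on it the points of $S_0$ in their order, followed by the points of $S_\infty$ in the reverse order. Attach a half-edge at each marked point, on one side of the circle for $S_0$ and on the other side for $S_\infty$. Join $h$ to $\bar h$ by a chord. Let $\Sigma_\Delta$ be the thickening of this trivalent ribbon graph.

A boundary component of $\Sigma_\Delta$ runs along the circle from $h$ to $h^+$, then along a chord to $\phi(h)$, and so on. So the boundary components correspond to the faces. Put
\[\QQ=\Perf(H)\times_{\Perf(k^S)}\Perf(k^\sE).\]

\begin{prop}\label{wheel}
The surface $\Sigma_\Delta$ has a framing for which
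\[\FF(\Sigma_\Delta)\simeq\QQ\times_{\Perf(\bK)}\Perf(k[z^{\pm1}]).\]
The circle with its rank one local systems corresponds to the skyscraper sheaves on $\operatorname{Spec}k[z^{\pm1}]$.
\end{prop}

\begin{proof}
Let $\mathbb X$ be the weighted projective line with weights $|S_0|$ at $0$ and $|S_\infty|$ at $\infty$. Its completion at these two points is described by $H$. Here $1_hH$ is a line bundle placed in degree $d_h$, and $a_h$ is an inclusion of line bundles with simple cokernel. By Lemma~\ref{glue},
\[\Perf(\mathbb X)\simeq\Perf(H)\times_{\Perf(\bK)}\Perf(k[z^{\pm1}]).\]
So the right-hand side in the statement is $\Perf(\mathbb X)\times_{\Perf(k^S)}\Perf(k^\sE)$.

By \cite{GL}, the line bundles in the two chains from the structure sheaf to the pullback of $\OO_{\mathbb P^1}(1)$ form a tilting bundle on $\mathbb X$. Its endomorphism algebra is the path algebra of two paths with common ends, whose arrows are labelled by $S_0$ and by $S_\infty$. The $h$-component of the functor to $\Perf(k^S)$ sends an $H$-module $M$ to the cone of $a_h:M1_{h^+}\to M1_h$. On representations of the quiver, this is the cone of the arrow $h$ shifted by $d_h$.

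Thus an object of the fibre product consists of a complex for each vertex of the quiver, a complex for each $e\in\sE$, and an exact triangle for each $h\in S$. The vertices of the quiver are the edges of our circle. The side on which a chord is attached records the direction of the arrow. So this is $\FF(\Sigma_\Delta)$ for a certain line field. The skyscrapers give the representations of dimension $(1,\dots,1)$ with invertible arrows, which are the rank one local systems on the circle.

It remains to orient the line field. Direct all arcs crossing the circle from the $S_\infty$ side to the $S_0$ side. The corners between them have degree zero, as the parity rule requires. In the triangle at $h$, the rule then directs the third arc along the circle or against it, according to the parity of $d_h$, and in the same way on both sides. Relative to the boundary orientation of the annulus around the circle, this direction is therefore $s_h$, up to a global sign. The two ends of a chord give the same orientation of its dual arc exactly when $s_{\bar h}=-s_h$. This is \eqref{parity}.
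\end{proof}

\begin{prop}\label{periph}
There is an equivalence $\PP(\Delta)\simeq\FF^\circ(\Sigma_\Delta)$.
\end{prop}

\begin{proof}
Consider the dg $G$-modules which are finitely generated and projective as graded modules, with their ordinary morphism complexes. They form a full subcategory of $\QQ$. Indeed, $G=H\times_{k^S}k^\sE$, the map $H\to k^S$ is onto, and over $H$ no resolutions are needed because its grading is inner. Such a module belongs to $\Perf(G)$ if its differential is strictly triangular.

Let $P$ be a face with $w(P)=0$, and let $\lambda\in k^*$. Let $N_{P,\lambda}$ be the sum of suitable shifts of the modules $1_{e(h)}G$, $h\in P$, with differential given by the arrows $a_h$, one of them multiplied by $\lambda$. Its $H$-component is a sum of shifts of the simple modules $\Cone(a_h)$. The module $\Cone(a_h)$ corresponds to the arc of the circle from $h$ to $h^+$. So the $N_{P,\lambda}$ are the graded boundary curves with rank one local systems, and they vanish in $\Perf(\bK)$.

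The kernel of left multiplication by $a_{\phi(h)}$ on $1_{e(h^+)}G$ is $a_hG$, and the analogous statement holds on the right. Hence $\hom(G,N_{P,\lambda})$ and $\hom(N_{P,\lambda},G)$ are acyclic. By Proposition~\ref{wheel}, it now suffices to show that $G$ and the $N_{P,\lambda}$ split generate $\QQ$.

A perfect complex over the hereditary order $H$ is a sum of shifts of modules $1_hH$ and of two-term complexes whose differential is a path of positive length. So every object of $\QQ$ has the form $(N,\delta'+\delta'')$. Here $N=\bar N\ot_{k^\sE}G$ with $\bar N$ finite dimensional, $\delta'$ collects the paths of length one, and $\delta''$ collects the longer ones.

Cutting each longer path in two, we factor $\delta''=\beta\alpha$ through a graded projective module $N'$, with $\alpha\delta'=0$, $\delta'\beta=0$ and $\alpha\beta=0$. Our object is then homotopy equivalent to $N'\oplus N\oplus N'$, suitably shifted. Up to signs, the differential has the components $\beta$, $\delta'$, $\alpha$, and the identity from the first copy of $N'$ to the second. This module has a filtration whose quotients are $(N,\delta')$ and two shifts of $N'$. So we may assume that $\delta''=0$.

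Now $\delta'=\sum\delta_h\ot a_h$ for linear maps $\delta_h:\bar N_{e(h)}\to\bar N_{e(h^+)}$ of degree $1-|a_h|$. The equation $\delta'^2=0$ says that $\delta_{h^+}\delta_h=0$. So a nonzero product of these maps follows a face. If all long products vanish, then $\delta'$ is strictly triangular.

Otherwise, the product around some face $P$, starting at $h_0$, is not nilpotent. Then $w(P)=0$, and this product has a homogeneous eigenvector $v_0$ with nonzero eigenvalue. Put $v_{i+1}=\delta_{h_i}v_i$. Each $v_i$ lies in the image of $\delta_{h_{i-1}}$, so it is killed by $\delta_{\bar h_i}$. It is not killed by $\delta_{h_i}$. Hence the vectors $v_i$, $0\le i<|P|$, are linearly independent, and they span a submodule isomorphic to a shift of some $N_{P,\lambda}$. The quotient has the same form as $N$, and we conclude by induction on $\dim\bar N$.
\end{proof}

\subsection{Proof of Theorem B}

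Let $X$ be the given object. By Proposition~\ref{two}, $\CC=\lan X,Y\ran$ for some $Y$ meeting $X$. By Theorem A, we can compute the type of $X$ using this $Y$. If $X$ is trigonometric, apply Propositions~\ref{recon} and~\ref{periph}.

If $X$ is elliptic, then \eqref{sandwich} gives $W=\End_{R_X}(\UU)$. By Lemma~\ref{morita} and \eqref{square},
\[\CC\simeq\Perf(R_X)\times_{\Perf(\KK)}\Perf(\OO),\]
where the functors are extensions of scalars. By Lemma~\ref{glue} this is $D^b(C_X)$. \qed

\subsection{Proof of Theorem C}

We use the classification \cite[Thm.~4.3]{HKK} in the following form: every indecomposable object of $\FF(\Sigma)$ is a primitive graded closed curve with an indecomposable local system. The next lemma is standard (compare \cite[Thm.~3.3]{OPS}).

\begin{lem}\label{simple}
A spherical object of $\FF(\Sigma)$ is a simple closed curve with a rank one local system. If it meets another spherical object, then the curve is not parallel to the boundary.
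\end{lem}

\begin{proof}
At a vertex, a reduced path makes one of three turns. Two equal turns have a one-dimensional morphism space, which restricts isomorphically to both their edges. Two distinct turns share one edge. For one ordering of the pair the morphism space restricts isomorphically to that edge, and for the other it vanishes.

Hence the morphism complex between two reduced paths is a direct sum over their maximal common segments. A segment with two ends contributes nonzero cohomology exactly when the paths cross along it. A closed segment contributes the cohomology of the circle with coefficients in the Hom of the two local systems.

For a spherical object the diagonal segment already accounts for $k\oplus k[-1]$. So the local system has rank one and there are no self-crossings. A boundary curve crosses nothing, which gives the second claim.
\end{proof}

\begin{lem}\label{converse}
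Let $\CC\subset\FF(\Sigma)$ be a thick $1$-Calabi--Yau subcategory, where $\Sigma$ is framed. If spherical objects $X,Y\in\CC$ meet, then $X$ is trigonometric.
\end{lem}

\begin{proof}
Cut $\Sigma$ along the simple curve $X$. Every piece contains a boundary component of $\Sigma$. Otherwise, as $X$ has winding number zero, the piece would have Euler characteristic zero, and $\Sigma$ would be a closed torus.

So we can attach chords to $X$ and obtain a trivalent graph onto which $\Sigma$ retracts. There are chords on both sides by Lemma~\ref{simple}, and we can arrange their ends as in the definition of $\Sigma_\Delta$. Since $X$ is graded, the corners along it can be given degree zero. Reading off the integers $d_h$, we identify $\Sigma$ with some $\Sigma_\Delta$. Condition \eqref{parity} holds because the line field is orientable.

By Proposition~\ref{wheel}, $X$ is the skyscraper at a point $z=\lambda$, and the stalk at $X$ is the completion there. For $a\in W^0$, the function $\str(a)$ is therefore rational in $z$ and regular away from $\lambda$. Its value at $q=0,\infty$ is
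\[\sum_{h\in S_q}(-1)^{d_h}\str(a\,|\,M_{e(h)}),\]
where $M_e$ is the complex which $Y$ assigns to the chord $e$. By \eqref{parity} the two values agree. So $\str(a)\,dz/z$ has residue zero at $\lambda$.

Writing $dz/z=g\omega$, we find $g\in W^\perp\cap\fM_+=k$. Thus $\omega$ pulls back to a nonzero multiple of $dz/z$ under the inclusion $k(C_X)\subset k(z)$. Of the three types, only the trigonometric one allows this.
\end{proof}

We can now prove Theorem C. By Proposition~\ref{two}, every spherical object of $\CC$ meets another one, so its type is defined.

If one of them is trigonometric, then Theorem B and Lemma~\ref{simple} realize $X_1,\dots,X_N$ as simple closed curves. Conversely, such a realization embeds $\CC$ into $\FF(\Sigma)$. Then every spherical object of $\CC$ is trigonometric by Lemma~\ref{converse}.

If one of them is elliptic, then $\CC\simeq D^b(E)$ for an elliptic curve $E$. There the skyscrapers are elliptic, as one sees by taking $Y=\OO_E$. Every spherical object is a shift of a skyscraper or of a simple vector bundle, and so is the image of a skyscraper under an autoequivalence. Hence all of them are elliptic.

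In the remaining case all spherical objects are rational. \qed

\end{document}
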